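# Commuting maps of the disk need not have a coincidence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct commuting Lipschitz self-maps $f,g$ of the closed planar disk with $f(x)\ne g(x)$ for every $x$. It follows that Horn's 1970 coincidence conjecture holds for a compact convex set only when that set is a point or a segment. The previously known counterexample is infinite-dimensional. The construction also answers the question of Hernández-Gutiérrez and Hoehn on coincidence-free commuting maps of a dendrite. On balls of dimension at least three we give real-analytic examples, and we determine exactly when a relation $f^k=g^k$ forces a coincidence.

## 1. The problem and the results

All maps are continuous. A *coincidence* of $f$ and $g$ is a point $x$ with $f(x)=g(x)$.

Horn [Ho] conjectured that any two commuting self-maps of a nonempty compact convex subset of a Banach space have a coincidence. When one map is the identity, this is the Brouwer–Schauder fixed point theorem.

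### Best previous results

- The conjecture holds on an interval [Ho], although commuting interval maps need not have a common fixed point (Boyce [Bo], Huneke [Hu]).
- Following Bellamy's tree-like continuum without the fixed point property [Be], Oversteegen and Rogers [OR] constructed finite trees $T_n$ and coincidence-free pairs $f_n,g_n:T_{n+1}\to T_n$ with $f_ng_{n+1}=g_nf_{n+1}$. The trees grow with $n$, so these are not self-maps.
- Hernández-Gutiérrez and Hoehn simplified that construction. They asked whether there are commuting coincidence-free self-maps of a tree, of the simple triod, or of a dendrite [HH, Question 2]. A *dendrite* is a locally connected metric continuum containing no circle.
- In September 2026, Temur [Te] used the Oversteegen–Rogers sequence to disprove Horn's conjecture on an infinite product of disks in Hilbert space. His example needs infinitely many coordinates.

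To my knowledge, the conjecture has remained open in every finite dimension $n\ge2$. The case of the disk is discussed in [Te] and posed in [MO]. See [Mc] for a survey.

### New results

**Theorem A.** For every $m\ge1$ there is a dendrite with $m+1$ self-maps that commute pairwise, no two of which have a coincidence.

**Theorem B.** Let $K$ be a convex subset of a real normed space, not contained in a line. For every $m\ge1$ there are $m+1$ Lipschitz self-maps of $K$ that commute pairwise, no two of which have a coincidence. In particular, this holds for the closed disk.

Consequently, Horn's conjecture holds for a nonempty compact convex set if and only if the set is a point or a segment.

**Theorem C.** Let $n\ge3$ and $k\ge2$, and let $B^n$ be the closed Euclidean unit ball. The following are equivalent.

1. There are commuting maps $f,g:B^n\to B^n$ with $f^k=g^k$ and no coincidence.
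2. There are real-analytic maps with these properties.
3. The integer $k$ is not a prime power.

## 2. The idea

The constructions can be viewed in light of Saveliev's observation [Sa] that Lefschetz coincidence theory needs only the *target* to be a manifold.

Let $M$ be a compact connected oriented $n$-manifold, let $Z$ be any space, and let $u:(Z,A)\to(M,\partial M)$ and $v:Z\to M$ be maps with no coincidence in $A$. With field coefficients, each class $\mu\in H_*(Z,A)$ defines a transfer $u_!^\mu:H_*(M)\to H_*(Z)$. If the Lefschetz class of $v_*u_!^\mu$ is nonzero, then $u$ and $v$ have a coincidence [Sa, Theorem 6.1]. When $M$ is a ball, it suffices that $u_*$ be nonzero on $H_n(Z,A)$ [Sa, Proposition 6.8].

This theorem constrains what a counterexample can look like. Given self-maps $f,g$ of $Z$ and a map $\lambda:Z\to M$, every coincidence of $(f,g)$ is a coincidence of $(\lambda f,\lambda g)$. The theorem applies to the latter pair and leaves two openings.

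**Move the forced coincidences into $A$.** Take $M=[-\infty,\infty]$. Two lifts of one degree-one circle map commute, and they differ by an integer at every finite point. The transfer is nonzero, so coincidences are unavoidable, but they occur only at $\pm\infty$. Since $Z$ need not be a manifold, we can put a Cantor set over each of these two points and separate $f$ from $g$ there. This gives Theorems A and B.

**Make the transfer vanish.** Let $h$ be a fixed-point-free rotation of $S^3$, and let $\sigma:S^3\to S^3$ commute with $h$. Then $h\sigma$ and $\sigma$ commute and have no coincidence. They extend to maps $B^4\to S^3$ exactly when $\sigma_*\sigma_!=(\deg\sigma)\,\mathrm{id}$ is zero. Conner and Floyd [CF] found equivariant maps of degree zero, and a refinement of their construction gives Theorem C.

The verifications below are direct and do not depend on the Lefschetz theorem. Splitting an endpoint to remove a fixed point goes back to Bellamy [Be]. Two-point compactifications of infinite cyclic covers appear in Bellamy–Lewis [BL]. Transporting commuting maps by a retraction is used in [HG] and [Te].

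## 3. The dendrite

Fix $m\ge1$. The case $m=1$ suffices for two maps and is written out at the end of this section.

### 3.1. Words

Use the alphabet $\{0,1,\dots,2m\}$. A finite or infinite word $\omega_1\omega_2\cdots$ is *admissible* if
$$\omega_i\ne\omega_j\qquad\text{whenever }0<|i-j|\le m.$$
Let $\Omega$ be the compact space of infinite admissible words, with the product topology. Let $s:\Omega\to\Omega$ delete the first letter.

Any partial assignment of letters satisfying this condition extends to an admissible word. Indeed, fill the empty positions one at a time. At most $2m$ of the $2m+1$ letters are forbidden at each step.

**Lemma 1.** There are maps $P_n:\Omega\to\Omega$, for $n\in\mathbb Z$, with the following properties.

- **(P1)** The word $P_n\omega$ depends only on $\omega_1,\dots,\omega_n$ and begins with these letters. For $n\le0$, this means that $P_n$ is constant.
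- **(P2)** For all $n$, all $\omega$, and all $i\ge2m$,
$$(P_n\omega)_{i+1}=(P_{n-1}s\omega)_i.$$

*Proof.* Fix $\zeta\in\Omega$. For each admissible word $u$ of length $m$, choose a word $\beta(u)$ of length $m$ such that the concatenation $u\,\beta(u)\,\zeta$ is admissible. The filling argument permits this.

For $n\ge m$, put
$$P_n\omega=\omega_1\cdots\omega_n\ \beta(\omega_{n-m+1}\cdots\omega_n)\ \zeta .$$
This word is admissible. Any $m+1$ consecutive letters lie either in $\omega_1\cdots\omega_n$ or in the final part $u\,\beta(u)\,\zeta$.

For $n<m$, prescribe $\omega_i$ at the positions $1\le i\le n$, and prescribe $\zeta_{i-n-m}$ at the positions $i>\max(n+m,0)$. These prescriptions are compatible. Fill the remaining positions by a choice depending only on $n$ and $\omega_1,\dots,\omega_n$.

Property (P1) holds by construction. For every $n\in\mathbb Z$ we also have
$$(P_n\omega)_i=\zeta_{i-n-m}\qquad\text{for }i>\max(n+m,0). \tag{1}$$

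If $n\ge m+1$, the defining formula gives $sP_n\omega=P_{n-1}s\omega$, which implies (P2). If $n\le m$ and $i\ge2m$, then (1) shows that both sides of (P2) equal $\zeta_{i+1-n-m}$. ∎

### 3.2. A tree that branches upward

Let $T$ be the quotient of $[-\infty,\infty]\times\Omega$ by the relation
$$(t,\omega)\sim(t,\omega')\iff \omega_i=\omega'_i\ \text{ for all integers } 1\le i<t+1.$$
This relation is closed, so $T$ is compact and metrizable. Write $[t,\omega]$ for a point of $T$, and call $\lambda[t,\omega]=t$ its *height*.

There is exactly one point of each height $t\le0$. For $n\ge1$, the edges between heights $n-1$ and $n$ correspond to the admissible words of length $n$. The points of height $+\infty$ form a copy of $\Omega$.

Put
$$c=5m-2,\qquad \varphi(t)=t+c\sin^2(\pi t),\qquad \varphi(\pm\infty)=\pm\infty .$$
The function $\varphi$ fixes every integer and satisfies $\varphi(t-1)=\varphi(t)-1$.

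Define $S,E:T\to T$ by
$$S[t,\omega]=[t-1,s\omega],\qquad 
E[t,\omega]=\begin{cases}[\varphi(t),P_{\lceil t\rceil}\omega],&t\in\mathbb R,\\ [t,\omega],&t=\pm\infty.\end{cases}$$
Thus $S$ moves the tree down one level. The map $E$ fixes the vertices and sends each edge on an upward excursion along the branch selected by $P_n$.

**Lemma 2.** The maps $S$ and $E$ are well defined and continuous.

*Proof.* If $\omega,\omega'$ agree at the positions $i<t+1$, then $s\omega,s\omega'$ agree at the positions $i<t$. So $S$ is well defined, and it is induced by a continuous map.

The map $E$ is well defined by (P1). It suffices to check continuity of $(t,\omega)\mapsto E[t,\omega]$.

On the closed set $[n-1,n]\times\Omega$ we have
$$E[t,\omega]=[\varphi(t),P_n\omega].$$
For $t>n-1$ this is the definition. For $t=n-1$, both sides equal $[n-1,\omega]$ by (P1). Since $P_n$ is locally constant, continuity on $\mathbb R\times\Omega$ follows.

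Suppose $(t_j,\omega^j)\to(+\infty,\omega)$. Then $\varphi(t_j)\to+\infty$ and, with the convention $P_\infty=\mathrm{id}$, property (P1) gives $P_{\lceil t_j\rceil}\omega^j\to\omega$. This proves continuity at height $+\infty$.

If $t_j\to-\infty$, then $\varphi(t_j)\to-\infty$. The compact space $T$ has only one point of height $-\infty$, so the images converge to it. ∎

**Lemma 3.** For every $a\ge2m-1$,
$$S^aES=S^{a+1}E.$$
Consequently the maps $U_a=S^aE$, for $a\ge2m-1$, commute pairwise.

*Proof.* At infinite heights $E$ is the identity, so the equation holds. For finite $t$, put $n=\lceil t\rceil$. Then
$$S^aES[t,\omega]=[\varphi(t)-a-1,\ s^aP_{n-1}s\omega],$$
$$S^{a+1}E[t,\omega]=[\varphi(t)-a-1,\ s^{a+1}P_n\omega].$$
For $j\ge1$, the $j$-th letters of these two words are $(P_{n-1}s\omega)_{j+a}$ and $(P_n\omega)_{j+a+1}$. They agree by (P2), since $j+a\ge2m$.

Applying the equation $b$ times gives
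$$U_aU_b=S^aES^bE=S^{a+b}E^2,$$
which is symmetric in $a$ and $b$. ∎

The maps $U_a$ still coincide at the single point of height $-\infty$. We remove this coincidence by making the tree branch downward as well.

### 3.3. Branching in both directions

Let $\rho(t)=-\tfrac12-t$, with $\rho(\pm\infty)=\mp\infty$. Define the compact space
$$X=\{(x,y)\in T\times T:\ \lambda(y)=\rho(\lambda(x))\}.$$

Write $T_+=\{x\in T:\lambda(x)\ge0\}$. Since $T$ has only one point of each nonpositive height, $X$ consists of three pieces.

- Where $\lambda(x)\ge0$, it is a copy of $T_+$, parametrized by $x$.
- Where $-\frac12\le\lambda(x)\le0$, it is an arc.
- Where $\lambda(x)\le-\frac12$, it is a copy of $T_+$, parametrized by $y$.

So $X$ is two locally finite rooted trees, each compactified by its ends, with their roots joined by an arc. It is a dendrite. Section 4 exhibits it explicitly as a compact metric tree in the plane.

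The map $U_a$ acts on heights by $F_a(t)=\varphi(t)-a$. Since $\sin^2(\pi\rho(t))=1-\sin^2(\pi t)$, we have $\varphi(\rho(t))=\rho(\varphi(t))+c$. Therefore
$$F_{c-a}\circ\rho=\rho\circ F_a. \tag{2}$$

Let $J=\{2m-1,2m,\dots,3m-1\}$. This set has $m+1$ elements and is preserved by $a\mapsto c-a$. For $a\in J$ define
$$\boxed{\,f_a(x,y)=(U_ax,\ U_{c-a}y).\,}$$

**Proof of Theorem A.** By Lemma 2 and equation (2), each $f_a$ is a continuous self-map of $X$. By Lemma 3, these maps commute pairwise.

Let $a\ne b$ belong to $J$, so that $0<|a-b|\le m$. Let $(x,y)\in X$ and put $t=\lambda(x)$.

- If $t$ is finite, then $U_ax$ and $U_bx$ have the different heights $\varphi(t)-a$ and $\varphi(t)-b$.
- If $t=+\infty$, write $x=[\infty,\omega]$. Then $U_ax=[\infty,s^a\omega]$ and $U_bx=[\infty,s^b\omega]$. The first letters $\omega_{a+1}$ and $\omega_{b+1}$ differ by admissibility.
- If $t=-\infty$, then $\lambda(y)=+\infty$. The same argument gives $U_{c-a}y\ne U_{c-b}y$.

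In every case $f_a(x,y)\ne f_b(x,y)$. ∎

**The case $m=1$.** The words are the sequences in $\{0,1,2\}$ with no two adjacent letters equal. One may take
$$\zeta=0101\cdots,\qquad \beta(0)=\beta(2)=1,\qquad \beta(1)=2.$$
Then $\varphi(t)=t+3\sin^2(\pi t)$, and the two maps are
$$f(x,y)=(SEx,\ S^2Ey),\qquad g(x,y)=(S^2Ex,\ SEy).$$

## 4. From the dendrite to the disk

Every dendrite embeds in the disk as a retract. Theorem A therefore already gives continuous examples on the disk. We now give a direct argument that also yields Lipschitz maps.

Put $q=2m+1$ and $\kappa=q+1$. Define an increasing homeomorphism $\eta:[-\infty,\infty]\to[-\frac32,1]$ as follows.

- For integers $n\ge0$, set $\eta(n)=1-\kappa^{-n}$, and interpolate linearly.
- On $[-\frac12,0]$, set $\eta(t)=t$.
- Extend to $t\le-\frac12$ by the rule $\eta\rho=\rho\eta$.

Let $v(x,y)=\eta(\lambda(x))$. Give each edge of $X$, and the middle arc, the length measured by $v$. Let $d$ be the resulting path metric, extended to the ends. Then $(X,d)$ is a metric tree (an $\mathbb R$-tree).

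The distance between two points is the total variation of $v$ along the arc joining them. On that arc, $v$ is either monotone or has one turning point. The second case occurs only when the two points lie on different branches of the same copy of $T_+$.

**Lemma 4.** The metric $d$ induces the topology of $X$, and $(X,d)$ has a bi-Lipschitz embedding in $\mathbb R^2$.

*Proof.* For $\omega\in\Omega$, let $\xi_\omega:[0,1]\to\mathbb R$ be the continuous function with $\xi_\omega(0)=0$ and slope $\omega_i/q$ on $[\eta(i-1),\eta(i)]$.

Define $\xi:X\to\mathbb R$ to be zero on the middle arc, and to be $\xi_\omega(\eta(t))$ at the point $[t,\omega]$ of either copy of $T_+$. Then $e=(\xi,v):X\to\mathbb R^2$ is well defined and continuous.

For two points of $X$, write $d$ for their distance and $\Delta e=(\Delta\xi,\Delta v)$ for the difference of their images. All slopes lie in $[0,1)$, so $|\Delta e|\le2d$. If $v$ is monotone on the joining arc, then $d=|\Delta v|\le|\Delta e|$.

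Otherwise the points are $[t,\omega]$ and $[t',\omega']$ in one copy of $T_+$, where $\omega,\omega'$ first differ at position $n+1$ and $t\ge t'>n$. We claim that
$$|\xi_\omega(\eta(n)+r)-\xi_{\omega'}(\eta(n)+r)|\ge\frac r{q\kappa}\qquad(0\le r\le\kappa^{-n}). \tag{3}$$

The interval $[\eta(n),\eta(n+1)]$ has length $q\kappa^{-n-1}$, and the two slopes there differ by at least $1/q$. So (3) holds on this interval, and at its right endpoint the difference is at least $\kappa^{-n-1}$.

The remaining interval $[\eta(n+1),1]$ has length $\kappa^{-n-1}$, and the slopes there differ by at most $(q-1)/q$. The difference therefore stays at least $\kappa^{-n-1}/q\ge r/(q\kappa)$. This proves (3).

Take $r=\eta(t')-\eta(n)$. Then $d=2r+|\Delta v|$, and (3) gives $|\Delta\xi|\ge r/(q\kappa)-|\Delta v|$. Hence
$$d\le(4q\kappa+1)|\Delta e|.$$

Thus $e$ is bi-Lipschitz for $d$. It is also a continuous injection of the compact space $X$, so $d$ induces the original topology. ∎

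**Lemma 5.** Each $f_a$ is Lipschitz for $d$.

*Proof.* We have $v f_a=G_av$, where $G_a=\eta F_a\eta^{-1}$. On $\mathbb R$, the function $F_a$ is Lipschitz and $|F_a(t)-t|\le c$. The slopes of $\eta$ at points a bounded distance apart have bounded ratio. Hence there is a constant $C$ such that
$$|\eta F_a(t)-\eta F_a(t')|\le C|\eta(t)-\eta(t')|\qquad\text{when }|t-t'|\le1.$$
By subdivision and continuity, $G_a$ is $C$-Lipschitz on $[-\frac32,1]$.

Let $\gamma$ parametrize the arc from $p$ to $p'$ in $X$. The variation of $v$ along $f_a\gamma$ is at most $C\,d(p,p')$. Any path from $f_a(p)$ to $f_a(p')$ passes through the turning point of their joining arc, if there is one. The variation of $v$ along such a path is therefore at least $d(f_a(p),f_a(p'))$. ∎

The next lemma is the standard extension argument of Aronszajn and Panitchpakdi [AP].

**Lemma 6.** Every $L$-Lipschitz map $r$ from a nonempty subset $Y$ of a metric space $Z$ into $X$ extends to an $L$-Lipschitz map $Z\to X$.

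*Proof.* Given $z\in Z\setminus Y$, consider the closed balls in $X$ with centers $r(y)$ and radii $L\,d_Z(y,z)$, for $y\in Y$. Any two meet, because $X$ is geodesic and
$$d(r(y),r(y'))\le L\,d_Z(y,z)+L\,d_Z(z,y').$$
These balls are compact subtrees. Finitely many pairwise intersecting subtrees of a tree have a common point, so by compactness all the balls do. Choose such a point as $r(z)$. Zorn's lemma completes the extension. ∎

**Proof of Theorem B.** The set $K$ contains a nondegenerate triangle. All norms on a plane are equivalent, so Lemma 4 gives a bi-Lipschitz embedding $\iota:X\to K$. Lemma 6 gives a Lipschitz map $r:K\to X$ with $r\iota=\mathrm{id}_X$.

Put
$$g_a=\iota f_a r:K\to K\qquad(a\in J).$$
These maps are Lipschitz by Lemma 5, and
$$g_ag_b=\iota f_af_br=\iota f_bf_ar=g_bg_a.$$
If $g_a(z)=g_b(z)$, then $f_a(r(z))=f_b(r(z))$, so $a=b$.

For completeness, we recall why the conjecture holds on a segment. If commuting self-maps $f,g$ of $[0,1]$ had no coincidence, we could assume $f-g\ge\delta>0$. Then for every $N$,
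$$f^N-g^N=\sum_{j=0}^{N-1}(f-g)\circ f^jg^{N-1-j}\ge N\delta,$$
which is impossible for large $N$. ∎

## 5. Real-analytic examples and common iterates

Let $p$ and $\ell$ be distinct primes. On $S^3\subset\mathbb C^2$ define
$$h(z_1,z_2)=(e^{2\pi i/p}z_1,\ e^{2\pi i/\ell}z_2).$$
This rotation has no fixed point. It generates a group $\Gamma$ of order $N=p\ell$, which acts freely on the connected open set $V=\{z_1z_2\ne0\}\subset S^3$.

The following lemma refines the degree-zero construction of Conner and Floyd [CF]; see also [Br, Chapter I, §8].

**Lemma 7.** There is a real-analytic map $\sigma:S^3\to S^3$ that commutes with $h$ and is not surjective.

*Proof.* **Step 1: an equivariant map whose degree is divisible by $N$.** Choose positive integers $a,b$ with
$$a\equiv1,\ b\equiv0\pmod p,\qquad a\equiv0,\ b\equiv1\pmod\ell .$$
The continuous map
$$\sigma_0(r_1e^{i\theta_1},r_2e^{i\theta_2})=(r_1e^{ia\theta_1},r_2e^{ib\theta_2})$$
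commutes with $h$.

Fix $y\in V$. It has $ab$ preimages, all in $V$, and $\sigma_0$ is an orientation-preserving local homeomorphism at each. They lie in distinct $\Gamma$-orbits, because $y$ has trivial stabilizer. These orbits make up $\sigma_0^{-1}(\Gamma y)$.

Since $N$ divides $ab$, we can choose representatives $x_1,\dots,x_{ab}$ of these orbits so that each point of $\Gamma y$ is the image of exactly $ab/N$ representatives.

**Step 2: a ball containing the representatives.** Join the $x_j$ by a path in $V$. Their images in the $3$-manifold $V/\Gamma$ are distinct. By general position, a small perturbation fixing the $x_j$ makes the projected path a smooth embedded arc.

A thin closed ball neighborhood of this arc lifts to a ball $D\subset V$ containing all the $x_j$ in its interior. The translates of $D$ are pairwise disjoint. In particular,
$$D\cap\sigma_0^{-1}(\Gamma y)=\{x_1,\dots,x_{ab}\}.$$

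**Step 3: removing the preimages.** Let $W=S^3\setminus\Gamma y$. For $\gamma\in\Gamma$, let $\Sigma_\gamma$ be the oriented boundary of a small ball about $\gamma y$. Counting local degrees in $D$ gives
$$(\sigma_0)_*[\partial D]=\frac{ab}{N}\sum_{\gamma\in\Gamma}[\Sigma_\gamma]=0\quad\text{in }H_2(W;\mathbb Z).$$
The sum vanishes because the spheres together bound the complement of the small balls.

The space $W$ is simply connected, so $\pi_2(W)\cong H_2(W;\mathbb Z)$ by the Hurewicz theorem. Hence $\sigma_0|_{\partial D}$ extends to a map $\tau:D\to W$.

Define $\sigma_1$ to be $\gamma\tau\gamma^{-1}$ on each $\gamma D$, and $\sigma_0$ elsewhere. This map is continuous, commutes with $h$, and misses $y$.

**Step 4: analytic approximation.** Choose a polynomial map $Q:\mathbb R^4\to\mathbb R^4$ within $\varepsilon$ of $\sigma_1$ on $S^3$. Its average
$$\overline Q(x)=\frac1N\sum_{\gamma\in\Gamma}\gamma^{-1}Q(\gamma x)$$
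is equivariant and is still within $\varepsilon$ of $\sigma_1$. For small $\varepsilon$, the map $\sigma=\overline Q/|\overline Q|$ is defined and real-analytic on $S^3$, commutes with $h$, and misses $y$. ∎

**Proof of Theorem C.** Clearly (2) implies (1).

*(3) implies (2).* Choose distinct primes $p,\ell$ dividing $k$, and take $\sigma$ from Lemma 7. Let $C\subset S^3$ be the complement of an open round cap that misses $\sigma(S^3)$. Stereographic projection from the center of the cap, followed by scaling, identifies $C$ real-analytically with $B^3$.

Since $h\sigma=\sigma h$, both
$$f=h\sigma|_C\qquad\text{and}\qquad g=\sigma|_C$$
map $C$ into itself. They satisfy
$$fg=h\sigma^2=gf,\qquad f^k=h^k\sigma^k=g^k.$$
They have no coincidence, because $h$ has no fixed point.

For $n>3$, precompose with the orthogonal projection $B^n\to B^3$ and postcompose with the inclusion $B^3\to B^n$. This preserves all the stated properties.

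*(1) implies (3).* We use Smith's theorem in the following form [Br, Chapter III, §7]: a finite $p$-group acting on a finite-dimensional compact metric space with the mod $p$ Čech cohomology of a point has a fixed point.

Suppose $k$ is a power of a prime $p$, and $f,g:B^n\to B^n$ commute and satisfy $f^k=g^k$. Form the inverse limit
$$Y=\{(x_0,x_1,\dots):x_j\in B^n,\ fg(x_{j+1})=x_j\text{ for all }j\}.$$
This is a nonempty compact metric space of dimension at most $n$. By continuity of Čech cohomology, it has the cohomology of a point.

Acting coordinatewise, $f$ and $g$ induce commuting self-maps $\hat f,\hat g$ of $Y$. Their composite is a homeomorphism, whose inverse deletes $x_0$. Thus $\hat f$ and $\hat g$ are both homeomorphisms.

The homeomorphism $H=\hat g^{-1}\hat f$ satisfies $H^k=\mathrm{id}$. By Smith's theorem it fixes a point $(x_0,x_1,\dots)$, and then $f(x_0)=g(x_0)$. So (1) fails when $k$ is a prime power. ∎

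## 6. What remains open

Our dendrite has infinitely many branch points. The finite-tree and simple-triod cases of [HH, Question 2] are not settled here. In dimension two our maps are Lipschitz, and we do not know whether the disk admits a $C^1$ example.

## References

[AP] N. Aronszajn and P. Panitchpakdi, *Extension of uniformly continuous transformations and hyperconvex metric spaces*, Pacific J. Math. 6 (1956), 405–439.

[Be] D. P. Bellamy, *A tree-like continuum without the fixed-point property*, Houston J. Math. 6 (1980), 1–13.

[BL] D. P. Bellamy and W. Lewis, *An orientation reversing homeomorphism of the plane with invariant pseudo-arc*, Proc. Amer. Math. Soc. 114 (1992).

[Bo] W. M. Boyce, *Commuting functions with no common fixed point*, Trans. Amer. Math. Soc. 137 (1969), 77–92.

[Br] G. E. Bredon, *Introduction to Compact Transformation Groups*, Academic Press, 1972.

[CF] P. E. Conner and E. E. Floyd, *On the construction of periodic maps without fixed points*, Proc. Amer. Math. Soc. 10 (1959), 354–360.

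[HG] J. P. Huneke and H. H. Glover, *Some spaces that do not have the common fixed point property*, Proc. Amer. Math. Soc. 29 (1971), 190–196.

[HH] R. Hernández-Gutiérrez and L. C. Hoehn, *A fixed-point-free map of a tree-like continuum induced by bounded valence maps on trees*, Colloq. Math. 151 (2018); arXiv:1608.08094.

[Ho] W. A. Horn, *Some fixed point theorems for compact maps and flows in Banach spaces*, Trans. Amer. Math. Soc. 149 (1970), 391–404.

[Hu] J. P. Huneke, *On common fixed points of commuting continuous functions on an interval*, Trans. Amer. Math. Soc. 139 (1969), 371–381.

[Mc] E. L. McDowell, *Coincidence values of commuting functions*, Topology Proc. 34 (2009).

[MO] *Two commuting mappings in the disk*, MathOverflow question, 2009.

[OR] L. G. Oversteegen and J. T. Rogers, Jr., *Fixed-point-free maps on tree-like continua*, Topology Appl. 13 (1982), 85–95.

[Sa] P. Saveliev, *Lefschetz coincidence theory for maps between spaces of different dimensions*, Topology Appl. 116 (2001); arXiv preprint, 1999.

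[Te] F. Temur, *A counterexample to Horn's coincidence conjecture*, arXiv:2609.06247 (2026).
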